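\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\WL}{WL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Adj}{Adj}
\DeclareMathOperator{\Hom}{Hom}

\title{The Weisfeiler-Leman Dimension of Finite Groups\\ is Logarithmic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brachter and Schweitzer introduced the Weisfeiler-Leman dimension of finite
groups and asked whether it is bounded. We show that it is not, and we determine
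its maximum for every group order up to a constant factor: among groups of
order~$n$ the maximum is $\Theta(\mu)$, where $\mu$ is the largest exponent in the
prime factorization of~$n$. Among groups of order at most~$n$ it is therefore
$\Theta(\log n)$. Logarithmic dimension occurs for groups of class~2 and odd
prime exponent~$p$ with commutator subgroup of order~$p^3$, whereas order~$p^2$
forces bounded dimension.

A second construction gives a logarithmic lower bound even when Spoiler may
place two pebbles per round. These groups have equal $\Theta(\log n)$-profiles
and isomorphic commuting graphs. We also exhibit groups that share these two
properties and have bounded dimension.
\end{abstract}

\section{Introduction}

Non-isomorphic finite groups can look very much alike. One measure of this is the
$k$-profile of a group, the multiset of isomorphism types of its $k$-generated
subgroups. Answering a question of Gowers, Glauberman and Grabowski~\cite{GG}
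found non-isomorphic groups of order~$n$ with equal
$\Theta(\sqrt{\log n})$-profiles, and Wilson~\cite{Wilson} reached the optimal
order $\Theta(\log n)$.

A much finer invariant is computed by the $k$-dimensional Weisfeiler-Leman
algorithm ($k$-WL), which captures first order logic with counting and a bounded
number of variables. For graphs, Cai, F\"urer and Immerman~\cite{CFI} proved that
the dimension needed to decide isomorphism can be linear in the number of
vertices. Brachter and Schweitzer~\cite{BS} defined the algorithm for groups and
encoded the CFI-graphs in groups of class~2 and exponent~$p$. Their main theorem
provides non-isomorphic groups with equal $\Theta(\sqrt{\log n})$-profiles, equal
class sizes, and commuting graphs that are indistinguishable in dimension
$\mathcal{O}(\sqrt{\log n})$. However, the groups themselves have dimension at
most~3. Brachter and Schweitzer asked whether some constant dimension suffices
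for all finite groups, and Grochow and Levet~\cite{GL2} record that even dimension
$o(\log n)$ had not been excluded. We are not aware of any earlier superconstant
lower bound.

\textbf{Contribution.} We answer both questions. Let $\WL(n)$ be the largest
Weisfeiler-Leman dimension of a group of order~$n$, and let $\mu(n)$ be the
largest exponent in the prime factorization of~$n$.

\begin{thm}\label{thm:main}
For every $n\geq 2$ we have
\[
  \frac{\mu(n)}{162}-3\;\leq\;\WL(n)\;\leq\;\mu(n)+1 .
\]
In particular, the largest dimension of a group of order at most $n$ is
$\Theta(\log n)$.
\end{thm}

The upper bound is immediate from known bounds on the number of generators. The
lower bound comes from the first part of the next theorem. The second part shows
that the commutator subgroups in it are as small as possible.

\begin{thm}\label{thm:genus}
Let $p$ be a prime.
\begin{enumerate}
\item For every $k\geq4$ there are two non-isomorphic groups of order
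$p^{162k+3}$ and class~2, with commutator subgroups of order $p^3$, on which
Duplicator wins the bijective $k$-pebble game. For odd $p$ they have exponent~$p$.
\item For odd $p$, every group $G$ of exponent $p$ and class at most~2 with
$|G'|\leq p^2$ has dimension at most~6.
\end{enumerate}
\end{thm}

With a worse constant in place of $162$ the groups are explicit. It follows that
fixed-point logic with counting does not capture polynomial time on finite groups
(Corollary~\ref{cor:fpc}).

The groups of~\cite{BS} have low dimension because one pebble on a product of
generators fixes a whole set of vertices. To avoid this we use equations whose
unknowns are $m\times m$ matrices, encoded so that a pebble fixes only the action
of each unknown on one column vector and one row vector. The equation
\[
  N+(M_1X_1-X_1M_1)+(M_2X_2-X_2M_2)=0
\]
has no solution $(X_1,X_2)$ if $\tr N\neq0$. This replaces the parity obstruction
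of the CFI-graphs. If $(M_1,M_2)$ is a dimension expander, then Spoiler needs
$\Omega(m)$ pebbles to expose it.

In the $q$-ary game of Hella~\cite{Hella}, Spoiler places up to $q$ pebbles
according to a single bijection. Three pebbles decide group isomorphism for
$q=3$. Grochow and Levet~\cite{GL2} studied the binary game on groups and left
its power in general open. We obtain a logarithmic lower bound for it as well.

\begin{thm}\label{thm:binary}
There is an $\varepsilon>0$ such that for every prime $p$ and every
$e\geq1/\varepsilon^2$ there are at least $p^{\varepsilon e^2}$ pairwise
non-isomorphic groups of order $p^e$, any two of which
\begin{itemize}
\item are indistinguishable in the binary game with
$\lfloor\varepsilon e\rfloor$ pebbles,
\item have equal $\lfloor\varepsilon e\rfloor$-profiles,
\item have isomorphic commuting graphs and equal sizes of conjugacy classes, and
\item are of class~2 and, for odd $p$, of exponent $p$.
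\end{itemize}
\end{thm}

Finally, we strengthen the main theorem of~\cite{BS} in its original form, with
the dimension kept bounded. Profiles of this size were already attained
in~\cite{Wilson}; the point is to have all the properties at once.

\begin{thm}\label{thm:bounded}
For every odd prime $p$ and every $m\geq7$ there are two non-isomorphic groups of
order $p^{2m+2}$ and dimension at most~6 which
\begin{itemize}
\item have equal $(m-1)$-profiles,
\item have isomorphic commuting graphs and equal sizes of conjugacy classes, and
\item are of class~2 and exponent $p$.
\end{itemize}
\end{thm}

\subsection{Further related work}

Most previous results on the dimension of groups are upper bounds. Low dimensions
detect many classical invariants~\cite{BS2} and identify various coprime
extensions~\cite{GL1}, and the binary game with boundedly many pebbles identifies
the groups without abelian normal subgroups~\cite{GL2}. Lower bounds were known
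for the weaker count-free algorithm~\cite{GL1,CL}. On the algorithmic side, Qiao
and Zhang have announced a polynomial-time isomorphism test for all finite groups
(see the account in~\cite{ZWZ}). We do not use it.

Several of our arguments are linear-algebraic versions of known ones. The rank gap
in Section~\ref{sec:unary} is modelled on the width lower bounds of Ben-Sasson and
Wigderson~\cite{BW} for Tseitin formulas. For other connections between ranks and
dimension expansion see~\cite{LQWWZ}. We prove non-isomorphism by a dimension
count in the style of Miyata~\cite{Miyata}, applied to the adjoint algebra
(see~\cite{BMW}). The closure in Section~\ref{sec:binary} follows the pattern of
closures in expander graphs (see~\cite{BN}) and of Hrushovski's
predimensions~\cite{Hr}.

\section{Preliminaries and notation}

\paragraph{Groups.} All groups are finite. We write $[g,h]=ghg^{-1}h^{-1}$, and
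$G'$ and $Z(G)$ denote the commutator subgroup and the center. Two tuples have the
same \emph{marked isomorphism type} if mapping one to the other extends to an
isomorphism of the subgroups they generate. If $G$ has odd prime exponent and
$G'\leq Z\leq Z(G)$, then by Baer's correspondence~\cite{Baer} the commutator map
$G/Z\times G/Z\to Z$ determines $G$ up to isomorphism.

\paragraph{Linear algebra.} Throughout, $p$ is a prime and $\F=\F_p$. Vector
spaces are finite-dimensional over~$\F$. For matrices, $[X,Y]=XY-YX$.

\subsection{The WL-algorithm and the pebble games}

We use Version II of $k$-WL from~\cite{BS}. It colors $k$-tuples by their marked
isomorphism type and then refines the coloring as for graphs. The
\emph{dimension} of $G$ is the least $k\geq2$ for which $k$-WL distinguishes $G$
from all groups not isomorphic to it. The other two versions change the dimension
by at most a constant factor~\cite[Theorem~3.9]{BS}.

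The \emph{$q$-ary $k$-pebble game} is played with $k$ pairs of pebbles on groups
$G$ and $H$ of equal order. In each round Spoiler lifts at most $q$ pairs, and
Duplicator chooses a bijection $f\colon G\to H$. For each lifted pair, Spoiler
then puts one pebble on some $g\in G$, and its partner goes on $f(g)$. Spoiler
wins as soon as the pebbled tuples differ in marked isomorphism type. Duplicator
wins if this never happens. The case $q=1$ is the \emph{bijective} game and $q=2$
is the \emph{binary} game. A win for Duplicator in the latter is also one in the
former.

We need two consequences of~\cite[Theorems~3.2 and~3.3]{BS}. If Duplicator wins
the bijective $(k+1)$-pebble game, then $k$-WL does not distinguish $G$ from $H$.
If $k$-WL does not distinguish $G$ from $H$, then they satisfy the same
$k$-variable sentences of first order logic with counting, where atomic formulas
are equations between group words. In that case, for each tuple in $G$ of length
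at most $k$ there is a tuple in $H$ satisfying the same $k$-variable formulas,
because there are only finitely many tuples.

\begin{lem}\label{lem:basic}
Suppose Duplicator wins the $q$-ary $k$-pebble game on $G$ and $H$.
\begin{enumerate}
\item $G$ and $H$ have equal $k$-profiles.
\item If $q,k\geq2$, they have isomorphic commuting graphs and equal sizes of
conjugacy classes.
\item Duplicator wins the same game on $G\times C$ and $H\times C$ for every group
$C$. If $G\not\cong H$, then $G\times C\not\cong H\times C$.
\end{enumerate}
\end{lem}
\begin{proof}
1. Let Spoiler place the pebbles one after another. Duplicator's strategy yields a
bijection $G^k\to H^k$ preserving marked isomorphism types. The number of
$k$-tuples generating a copy of a group $S$ is the number of copies of $S$ times
the number of generating $k$-tuples of~$S$.

2. If Spoiler lifts two pairs, Duplicator's bijection must preserve commutation
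and non-commutation. It thus also preserves the orders of centralizers.

3. Duplicator plays the identity on $C$. The last claim follows from the
Krull-Remak-Schmidt theorem.
\end{proof}

\section{Dimension expanders}

Let $T=\F^c$ and let $P\colon T\otimes\F^m\to\F^a$ be linear. We write
$P_tr=P(t\otimes r)$, and for a subspace $D\leq\F^m$ we put
\[
  \kappa_P(D)=\dim\bigl(\ker P\cap(T\otimes D)\bigr).
\]
The following counting argument is standard.

\begin{lem}\label{lem:random}
Let $0<\theta<c$ and $\ell\leq m$, and suppose that
$\theta(a-(c-\theta)\rho)\geq m-\rho+7$ for all integers $1\leq\rho\leq\ell$.
With probability greater than $3/4$, a uniformly random $P$ satisfies
$\kappa_P(D)\leq\theta\dim D$ for all $D$ with $\dim D\leq\ell$.
\end{lem}
\begin{proof}
The space $\F^s$ has at most $4p^{j(s-j)}$ subspaces of dimension $j$. Fix $\rho$
and let $j=\lfloor\theta\rho\rfloor+1$. A given $j$-dimensional subspace lies in
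$\ker P$ with probability $p^{-ja}$. Hence the probability that some $D$ of
dimension $\rho$ has $\kappa_P(D)\geq j$ is at most
\[
  16\,p^{\rho(m-\rho)-j(a-c\rho+j)}
  \leq16\,p^{\rho(m-\rho)-\theta\rho(a-c\rho+\theta\rho)}
  \leq16\,p^{-7\rho}.
\]
The sum over all $\rho\geq1$ is at most $16/127<1/4$.
\end{proof}

\begin{dfn}
Let $\eta>0$. A pair of $m\times m$ matrices $(M_1,M_2)$ is an
\emph{$(\eta,\ell)$-expander} if $\dim(D+M_1D+M_2D)\geq(1+\eta)\dim D$ for all
$D\leq\F^m$ with $\dim D\leq\ell$.
\end{dfn}

\begin{cor}\label{cor:exp}
Let $m\geq84$.
\begin{enumerate}
\item There is a $(1/2,m/3)$-expander of $m\times m$ matrices.
\item There is a map $P\colon\F^{101}\otimes\F^m\to\F^{4m}$ with
$\kappa_P(D)\leq\frac13\dim D$ whenever $\dim D\leq m/202$.
\end{enumerate}
\end{cor}
\begin{proof}
1. Take $c=3$, $a=m$ and $\theta=3/2$. The hypothesis of Lemma~\ref{lem:random}
reads $m/2-5\rho/4\geq7$, which holds for $\rho\leq m/3$. View $P$ as three square
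matrices $P_0,P_1,P_2$. The conclusion says that
$\dim(P_0D+P_1D+P_2D)\geq\frac32\dim D$. Since $P_0$ is invertible with
probability greater than $1/4$, both events can occur together. Put
$M_j=P_0^{-1}P_j$.

2. Take $c=101$, $a=4m$ and $\theta=1/3$. For $\rho\leq m/202$ we have
$\theta(a-c\rho)\geq7m/6\geq m+7$.
\end{proof}

For explicit groups we use the monotone expanders of Bourgain and
Yehudayoff~\cite{BY}, which are dimension expanders over every field~\cite{DS,DW}.
That is, there are constants $d$ and $\eta_0>0$ such that for all large $m_0$ one
can compute in polynomial time $m_0\times m_0$ matrices $L_1,\dots,L_d$ with
$\dim(D+\sum_iL_iD)\geq(1+\eta_0)\dim D$ whenever $\dim D\leq m_0/2$. A block
construction familiar from wild matrix problems reduces $d$ to~2.

\begin{lem}\label{lem:explicit}
Let $h=d+2$. Consider matrices of $h\times h$ blocks of size $m_0$. Let $M_1$ have
identity blocks in the positions $(i,i+1)$. Let $M_2$ have identity blocks in the
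positions $(i+1,i)$ and $L_i$ in position $(i+2,i)$. All other blocks are zero.
Then $(M_1,M_2)$ is an $(\eta_0/(7h^4),\,m_0/(2h))$-expander.
\end{lem}
\begin{proof}
The block matrix units are $E_{ij}=M_1^{h-i}M_2^{h-1}M_1^{j-1}$, and
$E_{1,i+2}M_2E_{ij}$ has $L_i$ in position $(1,j)$ and zeros elsewhere. Let
$\mathcal W$ consist of the latter matrices and the $E_{1j}$. These are at most
$h^2$ words in $M_1,M_2$, each of length at most $7h$.

Let $\dim D\leq m_0/(2h)$ and $\dim(D+M_1D+M_2D)=\dim D+x$. By induction on
$\lambda$, a word $w$ of length $\lambda$ satisfies
$\dim(D+wD)\leq\dim D+\lambda x$. Hence $D^+=D+\sum_{w\in\mathcal W}wD$ has
dimension at most $\dim D+7h^3x$. Let $B\cong\F^{m_0}$ be the first block and
$D_0=\sum_jE_{1j}D\leq B$. Then $\frac1h\dim D\leq\dim D_0\leq m_0/2$, and
\[
  D\cap B\;\leq\;D_0\;\leq\;D_0+\textstyle\sum_iL_iD_0\;\leq\;D^+\cap B .
\]
Therefore $\frac{\eta_0}{h}\dim D\leq\eta_0\dim D_0\leq7h^3x$.
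\end{proof}

\section{Constructing groups of logarithmic dimension}\label{sec:unary}

Let $R=\F^m$. Fix an $(\eta,\ell)$-expander $(M_1,M_2)$ on $R$ and an integer
$k\geq1$ with $(1+4/\eta)k\leq\ell$. In this section $j$ ranges over $\{1,2\}$.

\begin{dfn}
Let $N$ be an $m\times m$ matrix. For $x=(r,v_1,v_2)\in R^3$ and
$y=(s,w_1,w_2)\in R^3$ put
\[
  B_N(x,y)=\Bigl(s^{\top}Nr+\sum_j(s^{\top}M_jv_j+w_j^{\top}M_jr),\;\;
  s^{\top}v_1+w_1^{\top}r,\;\;s^{\top}v_2+w_2^{\top}r\Bigr)\in\F^3 .
\]
The group $H_N$ is the set $R^3\times R^3\times\F^3$ with the product
\[
  (x,y,z)(x',y',z')=(x+x',\;y+y',\;z+z'+B_N(x,y')).
\]
\end{dfn}

This is a group of order $p^{6m+3}$, since $B_N$ is bilinear. The commutator of
the two elements above is central, with last entry
\[
  \beta_N\bigl((x,y),(x',y')\bigr)=B_N(x,y')-B_N(x',y).
\]
Also $(x,y,z)^p=(0,0,\binom p2B_N(x,y))$, so $H_N$ has exponent $p$ if $p$ is odd.
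Suppose a linear form $(\lambda_0,\lambda_1,\lambda_2)$ vanishes on all values of
$B_N$. Taking $r=0$ gives $\lambda_0M_j+\lambda_jI=0$ for both $j$. The matrices
of an expander are not both scalar, so the form is zero. Hence $H_N'=\F^3$, and
$\beta_N$ is the commutator map on $L=H_N/H_N'=R^3\times R^3$.

\subsection{The groups are not isomorphic}

Let $\Adj_N$ be the space of pairs $(\varphi,\psi)$ of endomorphisms of $L$ with
$\beta_N(\varphi u,u')=\beta_N(u,\psi u')$ for all $u,u'\in L$. Its dimension is
unchanged by base changes in $L$ and $\F^3$, so it is an isomorphism invariant
of~$H_N$.

\begin{lem}\label{lem:noniso}
If $\tr N\neq0$, then $\dim\Adj_N<\dim\Adj_0$. In particular $H_N\not\cong H_0$.
\end{lem}
\begin{proof}
Write $L=L_0\oplus L_1$, where $L_0$ is given by $r=s=0$ and $L_1$ by
$v_j=w_j=0$. Put $L_i=0$ for all other $i$. An endomorphism has degree $d$ if it
maps each $L_i$ into $L_{i-d}$. A bilinear map has degree $d$ if it vanishes on
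$L_i\times L_{i'}$ unless $i+i'=d$. Degrees add when an endomorphism is inserted
into a bilinear map. The map $\beta_0$ has degree~1, and $\beta_N-\beta_0$ has
degree~2.

For $d\in\{-1,0,1\}$ consider the elements of $\Adj_N$ with no component of degree
less than $d$, and let $A_d$ be the space of their components of degree $d$. Then
$\dim\Adj_N=\sum_d\dim A_d$. Comparing terms of degree $d+1$ in the defining
equation shows $A_d\leq\Adj_0$. Let $\pi_i$ be the projection onto $L_i$. The pair
$(\pi_1,\pi_0)$ has degree~0 and lies in $\Adj_0$, so it suffices to show that it
is not in~$A_0$.

Suppose $(\pi_1+\varphi,\pi_0+\psi)\in\Adj_N$ with $\varphi,\psi$ of degree~1. For
$u=((r,0,0),0)$ and $u'=(0,(s,0,0))$ we get
\[
  (s^{\top}Nr,0,0)+\beta_0(\varphi u,u')=\beta_0(u,\psi u').
\]
Write the $v_j$-entry of $\varphi u$ as $X_jr$ and the $w_j$-entry of $\psi u'$ as
$Y_j^{\top}s$. As $r$ and $s$ are arbitrary, the last two coordinates give
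$X_j=Y_j$, and the first gives $N+\sum_jM_jX_j=\sum_jY_jM_j$. Taking traces yields
$\tr N=0$, a contradiction.
\end{proof}

\subsection{A strategy for Duplicator}

For a pair $X=(X_1,X_2)$ of $m\times m$ matrices let
$\Delta(X)=N+\sum_j[M_j,X_j]$. Let $\varphi_X\colon H_0\to H_N$ be the bijection
that replaces $v_j$ by $v_j+X_jr$ and $w_j$ by $w_j-X_j^{\top}s$ and fixes $r$,
$s$ and $z$. Substituting gives
\begin{equation}\label{eq:error}
  B_N(\varphi_Xx,\varphi_Xy)=B_0(x,y)+(s^{\top}\Delta(X)r,\,0,\,0).
\end{equation}

In what follows, $U$ and $S$ are subspaces of $R$ of dimension at most $k$. Let
$\cL(U,S)$ be the span of the matrices $ru^{\top}$ and $us^{\top}$ with $r\in U$,
$s\in S$ and $u\in R$. With $b=(1+2/\eta)k$, define
\[
  \cZ(U,S)=\{Z\in\F^{m\times m}\mid \rank Z\leq b\text{ and }
  [Z,M_1],[Z,M_2]\in\cL(U,S)\}.
\]
Expansion is used only through the following lemma.

\begin{lem}\label{lem:gap}
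The set $\cZ(U,S)$ is a vector space. It contains $rs^{\top}$ for all $r\in U$ and
$s\in S$, and $\cZ(0,0)=0$.
\end{lem}
\begin{proof}
Let $Z$ be a linear combination of two elements of $\cZ(U,S)$. Its commutators
with the $M_j$ lie in $\cL(U,S)$, and $\rho=\rank Z\leq2b$. We must show
$\rho\leq b$, and may assume $\rho>k$. Let $S^\perp$ be the set of $u$ with
$s^{\top}u=0$ for all $s\in S$. Every matrix in $\cL(U,S)$ maps $S^\perp$ into
$U$. So for $u\in S^\perp$,
\[
  M_jZu=ZM_ju-[Z,M_j]u\in\im Z+U .
\]
Since $\dim ZS^\perp\geq\rho-k$, there is a subspace $D\leq ZS^\perp$ of dimension
$\rho-k\leq2b-k\leq\ell$. It satisfies $D+M_1D+M_2D\leq\im Z+U$. Hence
$(1+\eta)(\rho-k)\leq\rho+k$, which is the inequality $\rho\leq b$.

The second claim follows from
$[rs^{\top},M_j]=r(s^{\top}M_j)-(M_jr)s^{\top}$. If $Z\in\cZ(0,0)$, then $\im Z$
is invariant under both $M_j$ and has dimension at most $\ell$, so it is zero.
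\end{proof}

Call $X$ \emph{consistent with $(U,S)$} if $\tr(Z\Delta(X))=0$ for all
$Z\in\cZ(U,S)$. Consistency is preserved when $U$ and $S$ shrink, and every $X$ is
consistent with $(0,0)$. If $X$ is consistent with $(U,S)$, then
$s^{\top}\Delta(X)r=\tr(rs^{\top}\Delta(X))=0$ for $r\in U$ and $s\in S$.
By~\eqref{eq:error}, $\varphi_X$ is then an injective homomorphism on the subgroup
$H_0(U,S)$ of all elements with $r\in U$ and $s\in S$.

\begin{lem}\label{lem:extend}
Let $U\leq U'$ and $S\leq S'$ have dimension at most $k$, and let $X$ be
consistent with $(U,S)$. Then there is an $X'$ consistent with $(U',S')$ such that
$\varphi_{X'}$ and $\varphi_X$ agree on $H_0(U,S)$.
\end{lem}
\begin{proof}
Write $\partial Z=([Z,M_1],[Z,M_2])$. On the space
$\partial\cZ(U',S')+\cL(U,S)^2$ of pairs of matrices define a linear form by
\[
  \partial Z+C\longmapsto-\tr(Z\Delta(X))
  \qquad\bigl(Z\in\cZ(U',S'),\ C\in\cL(U,S)^2\bigr).
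\]
This is well defined. Indeed, $\cZ(U',S')$ is a vector space, and if one of its
elements $Z$ has $\partial Z\in\cL(U,S)^2$, then $Z\in\cZ(U,S)$ and so
$\tr(Z\Delta(X))=0$. Extend the form to all pairs of matrices and write it as
$(C_1,C_2)\mapsto\sum_j\tr(C_jY_j)$. Put $X'=X+Y$. For $Z\in\cZ(U',S')$ we have
\[
  \tr(Z\Delta(X'))=\tr(Z\Delta(X))+\sum_j\tr([Z,M_j]Y_j)=0 .
\]
The form vanishes on $\cL(U,S)^2$, which means that $Y_jr=0$ for $r\in U$ and
$s^{\top}Y_j=0$ for $s\in S$. So the two maps agree on $H_0(U,S)$.
\end{proof}

\begin{thm}\label{thm:unary}
For every $N$, Duplicator wins the bijective $k$-pebble game on $H_0$ and $H_N$.
\end{thm}
\begin{proof}
Let $U$ and $S$ be spanned by the $r$-entries and the $s$-entries of the pebbled
elements of $H_0$. Duplicator maintains an $X$, consistent with $(U,S)$, such that
$\varphi_X$ maps every pebbled element to its partner. Since the pebbled elements
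lie in $H_0(U,S)$, Spoiler does not win in such a position. The invariant holds at
the start, and it is preserved when Spoiler lifts a pair.

After the pair is lifted, $U$ and $S$ have dimension less than $k$. For each
$(r,s)\in R^2$, Lemma~\ref{lem:extend} gives an $X^{r,s}$ consistent with
$(U+\F r,S+\F s)$. Duplicator maps the elements with entries $r$ and $s$ by
$\varphi_{X^{r,s}}$. This map is a bijection onto the elements of $H_N$ with the
same entries $r$ and $s$, so Duplicator has chosen a bijection $H_0\to H_N$. If
Spoiler pebbles an element with entries $r$ and $s$, the invariant holds
with~$X^{r,s}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}, Part 1]
Take $m=27k$ and a $(1/2,9k)$-expander from Corollary~\ref{cor:exp}. For $N$ of
trace~1, apply Lemma~\ref{lem:noniso} and Theorem~\ref{thm:unary}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu=\mu(n)$, let $p^\mu$ divide $n$, and put
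$k=\lfloor(\mu-3)/162\rfloor$. If $k\leq3$, the claimed lower bound is less
than~2 and holds trivially. Otherwise multiply both groups from Part~1 of
Theorem~\ref{thm:genus} by a cyclic group of order $n/p^{162k+3}$. By
Lemma~\ref{lem:basic} the products are non-isomorphic and are not distinguished by
$(k-1)$-WL. So $\WL(n)\geq k\geq\mu/162-3$.

For the upper bound we use a theorem of Guralnick~\cite{Gur} and
Lucchini~\cite{Luc}: a group whose Sylow subgroups are all $d$-generated is
$(d+1)$-generated. Thus a group $G$ of order $n$ has a generating
$(\mu+1)$-tuple. A group of order $n$ in which the initial color of this tuple
occurs is isomorphic to~$G$. The last claim follows from $\mu(n)\leq\log_2n$,
with equality for powers of~2.
\end{proof}

\subsection{Two consequences}

\begin{cor}\label{cor:fpc}
Fixed-point logic with counting does not capture polynomial time on finite groups.
\end{cor}
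\begin{proof}
Fix $p$ and use the expanders of Lemma~\ref{lem:explicit}, for which we may take
$k=\Omega(m)$. Consider the groups $G$ such that $G'$ is central, $G'$ and $G/G'$
are elementary abelian, and $G$ agrees with one of the groups $H_0$ in its order
and in the dimension of $\Adj$. This class is closed under isomorphism, and it is
decidable in polynomial time by linear algebra. It contains every $H_0$ and no
$H_N$ with $\tr N\neq0$. For each sentence of the logic there is a $k$ such that
the sentence does not separate structures on which Duplicator wins the bijective
$k$-pebble game~\cite{Otto}. Now apply Theorem~\ref{thm:unary}.
\end{proof}

The same groups show that the binary game is stronger than the bijective one.

\begin{cor}\label{cor:five}
If $\tr N\neq0$, Spoiler wins the binary 5-pebble game on $H_0$ and $H_N$.
\end{cor}
\begin{proof}
Spoiler pebbles a basis of $H_0'$, which fixes an embedding
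$\gamma\colon H_0'\to H_N$, and then lifts the other two pairs. To survive,
Duplicator needs a bijection $f$ with $[f(g),f(g')]=\gamma([g,g'])$ for all
$g,g'$. Then $\gamma$ has image $H_N'$, and $f$ maps the center onto the center.
Moreover $f(gg')$ and $f(g)f(g')$ have the same commutator with every element, so
they agree modulo the center. Thus $f$ and $\gamma$ induce an equivalence of
$\beta_0$ and $\beta_N$ modulo their radicals. The radicals have equal dimension,
so $\beta_0$ and $\beta_N$ are equivalent. This contradicts
Lemma~\ref{lem:noniso}.
\end{proof}

\section{A lower bound for the binary game}\label{sec:binary}

Corollary~\ref{cor:five} shows that Theorem~\ref{thm:binary} needs different
groups. Let $k\geq2$, $\ell=30k+2$, $m=202\ell$ and $c=101$. Put $T=\F^c$,
$R=\F^m$ and $A=\F^{4m}$, and fix $P\colon T\otimes R\to A$ as in Part~2 of
Corollary~\ref{cor:exp}.

\subsection{Modules, twists and groups}

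\begin{dfn}
A \emph{module} is a vector space $Q$ with a subspace $Q_0$ and a bilinear map
$T\times Q\to Q_0$, $(t,u)\mapsto t\cdot u$, such that $T\cdot Q_0=0$. A
\emph{submodule} is a subspace $U$ with $T\cdot U\subseteq U$. We put
$U_0=U\cap Q_0$ and $(Q/U)_0=(Q_0+U)/U$, and we define
\[
  \tau(Q)=\dim Q/Q_0,\qquad
  \omega(Q)=c\,\tau(Q)-\dim Q_0-\tfrac25\,\tau(Q).
\]
\end{dfn}

Both functions are additive, so that for example
$\omega(Q)=\omega(U)+\omega(Q/U)$. A module generated by one element has either
$\tau=0$ and $\dim Q_0\leq1$, or $\tau=1$ and $\dim Q_0\leq c$. In both cases
$\omega\geq-1$. Hence adding a generator to a submodule lowers $\omega$ by at
most~1.

After choosing a complement $\bar R$ of $Q_0$, we can write $Q=\bar R\oplus Q_0$
and $t\cdot(r,a)=(0,\bar P_tr)$ for a linear map
$\bar P\colon T\otimes\bar R\to Q_0$. If a submodule $U$ projects onto
$D\leq\bar R$, then $U_0\supseteq\bar P(T\otimes D)$, and so
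\begin{equation}\label{eq:omega}
  \omega(U)\leq\kappa_{\bar P}(D)-\tfrac25\dim D,
  \quad\text{with equality for }U=D\oplus\bar P(T\otimes D).
\end{equation}
We use the following two modules:
\begin{align*}
  W&=R\oplus A, & W_0&=A, & t\cdot(r,a)&=(0,P_tr),\\
  V&=A^*\oplus R^*, & V_0&=R^*, & t\cdot(\alpha,\sigma)&=(0,\alpha\circ P_t).
\end{align*}
By~\eqref{eq:omega} and the choice of $P$,
\begin{equation}\label{eq:W}
  \omega(U)\leq-\tau(U)/15
  \quad\text{for all submodules $U\leq W$ with }\tau(U)\leq\ell .
\end{equation}

\begin{dfn}
A \emph{twist} on a module $Q$ is a bilinear map $T\times Q\to R^*$,
$(t,u)\mapsto N_tu$, that vanishes on $T\times Q_0$. A \emph{splitting} of $N$ on
a submodule $U$ is a linear map $h\colon U\to V$ with $h(U_0)\subseteq R^*$ and
\[
  h(t\cdot u)=t\cdot h(u)+N_tu\qquad(t\in T,\ u\in U).
\]
\end{dfn}

Let $N$ be a twist on $W$. Any product of two of the operators
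$(w,v)\mapsto(t\cdot w,\,t\cdot v+N_tw)$ is zero. Therefore
\[
  (w,v)\longmapsto(w+t\cdot w,\;v+t\cdot v+N_tw)
\]
defines an action of the additive group $T$ on $W\oplus V$. Let
$G_N=(W\oplus V)\rtimes T$ be the semidirect product, with elements $(w,v,t)$. Its
order is $p^{e_0}$, where $e_0=10m+101$. It is non-abelian, and its commutators
lie in the central subgroup $A\oplus R^*$, so it has class~2. The $p$-th power of
$(w,v,t)$ is $\binom p2(t\cdot w,\,t\cdot v+N_tw,\,0)$, which is trivial for
odd~$p$.

\begin{lem}\label{lem:count}
The groups $G_N$ fall into at least $p^{m^2/2}$ isomorphism classes.
\end{lem}
\begin{proof}
There are $p^{101m^2}$ twists on $W$. Fix bases of $W$, $V$ and $T$, which
together have $e_0$ elements. Each element of $G_N$ is an ordered product of
powers of these, with exponents that do not depend on $N$. So an isomorphism from
$G_N$ to a fixed group $G$ is determined, as a map of sets, by $e_0$ elements
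of~$G$. This map determines the product in $G_N$ and hence $N$. Thus each
isomorphism class contains $G_N$ for at most $p^{e_0^2}$ twists $N$. Finally,
$101m^2-(10m+101)^2\geq m^2/2$ because $m>6000$.
\end{proof}

\subsection{Extending splittings}

Questions about extending a splitting can be passed to a quotient. Let $h$ be a
splitting of $N$ on $U\leq Q$. Extend it to a linear map $\tilde h\colon Q\to V$
with $\tilde h(Q_0)\subseteq R^*$. The expression
$N_tu+t\cdot\tilde h(u)-\tilde h(t\cdot u)$ lies in $R^*$ and vanishes for
$u\in U+Q_0$. So it defines a twist $\bar N$ on $Q/U$, the \emph{residual twist}.
If $g$ is a splitting of $\bar N$ on $U'/U$, then
\begin{equation}\label{eq:lift}
  u\longmapsto\tilde h(u)+g(u+U)
\end{equation}
is a splitting of $N$ on $U'$ that extends $h$.

\begin{lem}\label{lem:split}
Let $Q$ be a module with $\tau(Q)\leq\ell$, all of whose submodules have
$\omega\leq2$. Then every twist on $Q$ has a splitting on all of $Q$.
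\end{lem}
\begin{proof}
Write $Q=\bar R\oplus Q_0$ as above. We look for a splitting
$h(r,a)=(Xr,Ya)$ with $X\colon\bar R\to A^*$ and $Y\colon Q_0\to R^*$. The
condition on $X$ and $Y$ is
\[
  (Y\bar P_tr)(s)-(Xr)(P_ts)=(N_tr)(s)\qquad(t\in T,\ r\in\bar R,\ s\in R).
\]
The left side is a trilinear form in $(t,r,s)$ that depends linearly on $(X,Y)$.
If some trilinear form does not arise in this way, then by duality there is a
nonzero tensor $Z=\sum_it_i\otimes r_i\otimes s_i$ with
\[
  \sum_i\bar P_{t_i}r_i\otimes s_i=0
  \qquad\text{and}\qquad
  \sum_ir_i\otimes P_{t_i}s_i=0 .
\]
Let $D\leq\bar R$ and $E\leq R$ be minimal with $Z\in T\otimes D\otimes E$. Both
are nonzero. By minimality, contraction with $Z$ embeds $E^*$ into $T\otimes D$.
The image lies in $\ker\bar P$ by the first equation. Using~\eqref{eq:omega} we
get
\[
  \dim E\leq\kappa_{\bar P}(D)\leq\tfrac25\dim D+2\leq\ell .
\]
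In the same way the second equation gives
$\dim D\leq\kappa_P(E)\leq\frac13\dim E$. Together these give
$3\dim D\leq\frac25\dim D+2$, which is impossible for $\dim D\geq1$.
\end{proof}

The next lemma supplies Duplicator's bijections. The function $F$ in it need not
be linear.

\begin{lem}\label{lem:pairs}
Let $N$ be a twist on $Q=\bar R\oplus Q_0$, and suppose $\kappa_{\bar P}(D)=0$
whenever $\dim D\leq2$. Then there is a function $F\colon Q\to R^*$ with the
following property. For all $u,u'\in Q$, some splitting $g$ of $N$ on the
submodule generated by $u$ and $u'$ satisfies $g(u)=F(u)$ and $g(u')=F(u')$.
\end{lem}
\begin{proof}
A linear map $g$ with values in $R^*$ is a splitting on a submodule projecting
onto $D\leq\bar R$ if and only if
\begin{equation}\label{eq:forced}
  g(0,\bar P_tr)=N_tr\qquad(t\in T,\ r\in D).
\end{equation}
If $\dim D\leq2$, then $\bar P$ is injective on $T\otimes D$,
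so~\eqref{eq:forced} defines a linear map on $\bar P(T\otimes D)$. For each line
$D$, extend this map to a linear map $y_D\colon Q_0\to R^*$. Define
\[
  F(r,a)=y_{\F r}(a)\ \text{ for }r\neq0,\qquad
  F(0,a)=\begin{cases}
    N_tr&\text{if }a=\bar P_tr\text{ for some }t,r,\\
    0&\text{otherwise.}
  \end{cases}
\]
This is well defined, since $\bar P_tr=\bar P_{t'}r'$ implies
$t\otimes r=t'\otimes r'$. Also $F(0,\lambda a)=\lambda F(0,a)$ for
$\lambda\in\F$.

Let $u=(r,a)$, $u'=(r',a')$ and $D=\F r+\F r'$. The submodule generated by $u$ and
$u'$ is $\F u+\F u'+\bar P(T\otimes D)$. Up to symmetry there are four cases.
\begin{itemize}
\item If $\dim D=2$, the sum is direct. Define $g$ by~\eqref{eq:forced} and by the
required values on $u$ and $u'$.
\item If $\dim D=1$ and $r,r'\neq0$, take $g(r'',a'')=y_D(a'')$.
\item If $r\neq0=r'$, use the same formula on $\F u\oplus\bar P(T\otimes D)$. If
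$u'$ lies in this subspace, then $a'=\bar P_tr$ for some $t$, and
$g(u')=N_tr=F(u')$. Otherwise we are free to set $g(u')=F(u')$.
\item If $D=0$, we only need $g$ to be linear on $\F u+\F u'$. This is possible
because $F$ commutes with scalars on $Q_0$.\qedhere
\end{itemize}
\end{proof}

\subsection{A strategy for Duplicator}

\begin{thm}\label{thm:binarygame}
For all twists $N$ and $N'$ on $W$, Duplicator wins the binary $k$-pebble game on
$G_N$ and $G_{N'}$.
\end{thm}
\begin{proof}
All splittings on submodules of $W$ will be splittings of $N'-N$. If $h$ is one on
$U$, then $(w,v)\mapsto(w,v+h(w))$ intertwines the two actions of $T$ on
$U\oplus V$. Hence $(w,v,t)\mapsto(w,v+h(w),t)$ embeds the subgroup
$(U\oplus V)\rtimes T$ of $G_N$ into $G_{N'}$. Duplicator therefore wins by
maintaining a submodule $U\leq W$ with $\tau(U)\leq15k+2$ and a splitting $h$ on
$U$ such that
\begin{enumerate}
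\item[(a)] every pebbled pair has the form $(w,v,t)$, $(w,v+h(w),t)$ with
$w\in U$, and
\item[(b)] $h$ extends to a splitting on every submodule $U'\geq U$ with
$\tau(U')\leq\ell$.
\end{enumerate}
At the start take $U=0$. Then (b) holds by~\eqref{eq:W} and Lemma~\ref{lem:split}.

Suppose Spoiler lifts one or two pairs. Let $U_1\leq U$ be generated by the
$W$-entries of the elements that remain pebbled, so that $\tau(U_1)\leq k$ and
$\omega(U_1)\geq-k$. Among the submodules of $W$ that contain $U_1$ and have
$\tau\leq\ell$, let $C$ maximize $\omega$. By~\eqref{eq:W},
\[
  -k\leq\omega(C)\leq-\tau(C)/15,
\]
so $\tau(C)\leq15k$. Hence $\tau(U+C)\leq\ell$, and by (b) we can extend $h$ to
$U+C$. Restrict the extension to $C$, and let $\tilde h\colon W\to V$ and $\bar N$
be a corresponding linear extension and residual twist on $Q=W/C$. Note that
$\tilde h$ agrees with $h$ on $U_1$.

By the choice of $C$, every submodule of $Q$ with $\tau\leq2$ has $\omega\leq0$.
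For $\dim D\leq2$, \eqref{eq:omega} now gives $\kappa_{\bar P}(D)\leq4/5$, that
is, $\kappa_{\bar P}(D)=0$. So Lemma~\ref{lem:pairs} provides a function $F$
for~$\bar N$. Duplicator plays the bijection
\[
  f(w,v,t)=\bigl(w,\;v+\tilde h(w)+F(w+C),\;t\bigr).
\]

Let $w$ and $w'$ be the $W$-entries of the elements Spoiler pebbles, with $w=w'$
if there is only one. Let $U^+$ be generated by $C$, $w$ and $w'$, so that
$\tau(U^+)\leq15k+2$. Lemma~\ref{lem:pairs} and~\eqref{eq:lift} give a splitting
$h^+$ on $U^+$ that satisfies (a) for the old and the new pebbles. To check (b),
let $U^+\leq U''\leq U'$ be submodules with $\tau(U')\leq\ell$. Then
\[
  \omega(U'')\leq\omega(C)\leq\omega(U^+)+2 .
\]
So $U'/U^+$ satisfies the hypothesis of Lemma~\ref{lem:split}. Applying that lemma
to the residual twist of $h^+$ and using~\eqref{eq:lift}, we extend $h^+$ to $U'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
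We have $e_0=60600k+4141$. Given a large $e$, take $k$ maximal with $e_0\leq e$.
Then $k$ and $m$ are at least an absolute constant times $e$. Multiply all $G_N$
by an elementary abelian group of order $p^{e-e_0}$, and apply
Lemma~\ref{lem:count}, Theorem~\ref{thm:binarygame} and Lemma~\ref{lem:basic}.
\end{proof}

\section{Similar groups of bounded dimension}

In this section $p$ is odd. We twice use a counting argument of
Lov\'asz~\cite{Lov}, which applies to groups and to matrix pencils over $\F$.
Suppose $|\Hom(S,X)|=|\Hom(S,X')|$ for all $S$ in a class closed under quotients.
Sorting homomorphisms by their kernels and using induction on $S$, we see that the
numbers of injective homomorphisms agree as well.

\subsection{Groups with equal logarithmic profiles}

Let $m\geq7$ and $q=p^m$, and let $\alpha\in\F_q$ have degree $m$ over $\F$. For
$t=(\lambda_1,\lambda_2)\in\F^2$ write $t(\alpha)=\lambda_1+\lambda_2\alpha$. Let
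$K_\alpha$ be the set $\F^2\times\F_q\times\F_q$ with the product
\[
  (t,x,y)(t',x',y')=(t+t',\;x+x',\;y+y'+t(\alpha)x').
\]
The commutator of these two elements is $(0,0,t(\alpha)x'-t'(\alpha)x)$. The group
has order $p^{2m+2}$, class~2 and exponent $p$. Its center is $Z=\{(0,0,y)\}$, and
$I=\{(0,x,y)\}$ is an abelian normal subgroup. Put $u_1=((1,0),0,0)$,
$u_2=((0,1),0,0)$ and $u_3=(0,1,0)$.

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
\emph{Commuting graphs.} The centralizer of an element of $I\setminus Z$ is $I$.
Two elements outside $I$ commute exactly if they have the same value of
$x/t(\alpha)$. So the commuting graph on the non-central elements is a disjoint
union of one clique of size $q^2-q$ and $q$ cliques of size $(p^2-1)q$. This does
not depend on $\alpha$, and it determines the class sizes.

\emph{Profiles.} Let $S$ be given by a presentation with $k<m$ generators. A word
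in elements $(t_i,x_i,y_i)$, $1\leq i\leq k$, evaluates to
\[
  \Bigl(\sum_ie_it_i,\;\;\sum_ie_ix_i,\;\;
  \sum_ie_iy_i+\sum_{i,j}c_{ij}\,t_i(\alpha)x_j\Bigr),
\]
where the integers $e_i$ and $c_{ij}$ depend only on the word. Fix
$t_1,\dots,t_k$ so that the first entries of all relators vanish. The remaining
conditions form a homogeneous linear system over $\F_q$ in the $x_i$ and $y_i$.
Its coefficients are polynomials in $\alpha$ over $\F$, of degree at most~1 in the
$k$ columns of the $x_i$ and constant in the others. Every minor is thus a
polynomial of degree less than $m$, and vanishes at $\alpha$ only if it is the
zero polynomial. So the rank of the system does not depend on $\alpha$, and
neither does $|\Hom(S,K_\alpha)|$. By Lov\'asz's argument, all $K_\alpha$ have the
same $(m-1)$-profile.

\emph{Non-isomorphism.} The subgroup $I$ consists of the elements whose
centralizer has order at least $q^2$, so isomorphisms respect it. For $u\notin I$
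the map $[u,\cdot\,]\colon I/Z\to Z$ is bijective and depends only on $uI$.
Consider the minimal polynomials of the operators
$[u,\cdot\,]^{-1}\circ[u',\cdot\,]$ with $u,u'\notin I$. They form an isomorphism
invariant set of at most $p^4$ polynomials. Taking $u=u_1$ and $u'=u_2$ shows that
this set contains the minimal polynomial of $\alpha$. There are at least
$p^m/(2m)>p^4$ monic irreducible polynomials of degree $m$, so
$K_{\alpha'}\not\cong K_\alpha$ for some $\alpha'$ of degree $m$.

\emph{Dimension.} Call a set \emph{definable} if it is defined by a formula with
the parameters $u_1,u_2,u_3$ and three further variables. The center, the
centralizer $I$ of $u_3$, and the cosets $u_iZ$ are definable. The coset
$(0,\alpha^{i+1},0)Z$ consists of the $g\in I$ such that $[u_1,g]=[u_2,g']$ for
some $g'\in(0,\alpha^i,0)Z$. Reusing variables, we see inductively that all these
cosets are definable. Products of definable sets are definable, so every coset of
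$Z$ is definable. So is every single element of $Z$, since it has the form
$[u_1,g]$ for all $g$ in some coset.

Suppose 6-WL does not distinguish $K_\alpha$ from $H$. Choose three parameters in
$H$ satisfying the same 6-variable formulas as $u_1,u_2,u_3$. With six variables
we can express that the exponent is $p$ and the class is~2. We can also express
that the above formulas list the cosets of the center and the elements of the
center without repetition, and what their products and commutators are. This gives
isomorphisms $K_\alpha/Z\to H/Z(H)$ and $Z\to Z(H)$ that respect the commutator
maps. By Baer's correspondence, $H\cong K_\alpha$.
\end{proof}

\subsection{Groups with small commutator subgroup}

A \emph{pencil} is a pair of linear maps between the same two vector spaces. We
use Kronecker's classification of indecomposable pencils and the following
consequence of Scharlau's classification~\cite{Sch} (see also~\cite{BMW}): two
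pairs of alternating forms are congruent if they are isomorphic as pencils.

\begin{proof}[Proof of Theorem~\ref{thm:genus}, Part 2]
Let $z_1,z_2$ be a basis of $G'$ and write
$[x,y]=z_1^{b_1(x,y)}z_2^{b_2(x,y)}$. (If $|G'|<p^2$, omit the missing $z_i$ and
put $b_i=0$.) With $L=G/G'$ we obtain a pencil $M_G=(b_1,b_2\colon L\to L^*)$.
Suppose 6-WL does not distinguish $G$ from $H$, and choose $z_1',z_2'\in H$
satisfying the same 6-variable formulas as $z_1,z_2$. Then $H$ has exponent $p$,
the $z_i'$ are central and independent, and they generate a subgroup containing
$H'$. So they define a pencil $M_H$ of the same dimensions as $M_G$. By the
results of Scharlau and Baer it suffices to show $M_G\cong M_H$. By Lov\'asz's
argument this follows if $|\Hom(S,M_G)|=|\Hom(S,M_H)|$ for every indecomposable
pencil~$S$.

This is clear for the pencil $0\to\F$. For any other $S$ in Kronecker normal form,
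the homomorphisms to $M_G$ correspond to the tuples $(x_1,\dots,x_s)\in L^s$ with
\[
  b_1x_i=b_2x_{i+1}\qquad(1\leq i<s)
\]
that satisfy neither, one or both of the boundary conditions
\[
  b_2x_1=0,\qquad b_1x_s=b_2\bigl(\textstyle\sum_i\gamma_ix_i\bigr).
\]
The length $s$, the $\gamma_i\in\F$ and the choice of conditions depend only on
$S$. We may count such tuples in $G^s$ instead, which multiplies their number by
$|G'|^s$. The relation $b_1x=b_2x'$ is expressed, with one extra variable $g$, by
\[
  \forall g\bigvee_{\lambda,\lambda',\lambda''\in\F}
  \bigl([x,g]=z_1^{\lambda}z_2^{\lambda'}\wedge
        [x',g]=z_1^{\lambda''}z_2^{\lambda}\bigr).
\]
Let $n_i(x,\sigma)$ be the number of admissible continuations
$(x_{i+1},\dots,x_s)$ given that $x_i=x$ and
$x_1^{\gamma_1}\cdots x_i^{\gamma_i}=\sigma$. Then $n_s(x,\sigma)\in\{0,1\}$ is
determined by the last boundary condition, and for $i<s$
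\[
  n_i(x,\sigma)=\sum_{x'\,:\,b_1x=b_2x'}
  n_{i+1}\bigl(x',\sigma (x')^{\gamma_{i+1}}\bigr).
\]
By downward induction on $i$, each statement $n_i(x,\sigma)=\nu$ can be written
with counting quantifiers in the variables $z_1,z_2,x,\sigma,x',\sigma'$, where
$\sigma'$ also serves as $g$. The total number of tuples is the sum of
$n_1(x,x^{\gamma_1})$ over the $x$ allowed by the first boundary condition, and is
expressible in the same way. It is therefore the same for $G$ and $H$.
\end{proof}

\section{Conclusion}

The Weisfeiler-Leman dimension of finite groups is unbounded, and for every order
the bound given by the number of generators is optimal up to a constant factor.
The three levels of Hella's hierarchy are distinct on groups:
Theorem~\ref{thm:unary} and Corollary~\ref{cor:five} separate the first from the
second, and Theorem~\ref{thm:binary} separates the second from the third.

We have not determined the best constant in Theorem~\ref{thm:main}, and we made
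little effort to optimize it. The groups in Theorem~\ref{thm:binary} rely on a
probabilistic choice of $P$, and it would be good to have explicit ones. All our
examples have large abelian normal subgroups, so they leave open whether the
dimension is bounded for groups without abelian normal subgroups.

\begin{thebibliography}{99}\small
\bibitem{Baer} R.~Baer. Groups with abelian central quotient group.
\emph{Trans. Amer. Math. Soc.} 44, 1938.
\bibitem{BW} E.~Ben-Sasson and A.~Wigderson. Short proofs are narrow: resolution
made simple. \emph{J. ACM} 48, 2001.
\bibitem{BN} C.~Berkholz and J.~Nordstr\"om. Near-optimal lower bounds on
quantifier depth and Weisfeiler-Leman refinement steps. arXiv:1608.08704.
\bibitem{BY} J.~Bourgain and A.~Yehudayoff. Expansion in
$\mathrm{SL}_2(\mathbb R)$ and monotone expanders. \emph{Geom. Funct. Anal.} 23,
2013.
\bibitem{BS} J.~Brachter and P.~Schweitzer. On the Weisfeiler-Leman dimension of
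finite groups. \emph{LICS} 2020. arXiv:2003.13745.
\bibitem{BS2} J.~Brachter and P.~Schweitzer. A systematic study of isomorphism
invariants of finite groups via the Weisfeiler-Leman dimension. arXiv:2111.11908.
\bibitem{BMW} P.~A. Brooksbank, J.~Maglione and J.~B. Wilson. A fast isomorphism
test for groups whose Lie algebra has genus 2. \emph{J. Algebra} 473, 2017.
\bibitem{CFI} J.~Cai, M.~F\"urer and N.~Immerman. An optimal lower bound on the
number of variables for graph identification. \emph{Combinatorica} 12, 1992.
\bibitem{CL} N.~A. Collins and M.~Levet. Count-free Weisfeiler-Leman and group
isomorphism. arXiv:2212.11247.
\bibitem{DS} Z.~Dvir and A.~Shpilka. Towards dimension expanders over finite
fields. \emph{Combinatorica} 31, 2011.
\bibitem{DW} Z.~Dvir and A.~Wigderson. Monotone expanders: constructions and
applications. \emph{Theory Comput.} 6, 2010.
\bibitem{GG} G.~Glauberman and \L.~Grabowski. Groups with identical $k$-profiles.
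\emph{Theory Comput.} 11, 2015.
\bibitem{GL1} J.~A. Grochow and M.~Levet. On the parallel complexity of group
isomorphism via Weisfeiler-Leman. \emph{J. Comput. Syst. Sci.} 156, 2026.
\bibitem{GL2} J.~A. Grochow and M.~Levet. On the descriptive complexity of groups
without abelian normal subgroups. \emph{GandALF} 2023. arXiv:2310.01007; full
version arXiv:2209.13725.
\bibitem{Gur} R.~M. Guralnick. On the number of generators of a finite group.
\emph{Arch. Math.} 53, 1989.
\bibitem{Hella} L.~Hella. Logical hierarchies in PTIME. \emph{Inform. and Comput.}
129, 1996.
\bibitem{Hr} E.~Hrushovski. A new strongly minimal set. \emph{Ann. Pure Appl.
Logic} 62, 1993.
\bibitem{LQWWZ} Y.~Li, Y.~Qiao, A.~Wigderson, Y.~Wigderson and C.~Zhang. On
linear-algebraic notions of expansion. arXiv:2212.13154.
\bibitem{Lov} L.~Lov\'asz. Operations with structures. \emph{Acta Math. Acad. Sci.
Hungar.} 18, 1967.
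\bibitem{Luc} A.~Lucchini. A bound on the number of generators of a finite group.
\emph{Arch. Math.} 53, 1989.
\bibitem{Miyata} T.~Miyata. Note on direct summands of modules. \emph{J. Math.
Kyoto Univ.} 7, 1967.
\bibitem{Otto} M.~Otto. \emph{Bounded Variable Logics and Counting}. Lecture Notes
in Logic 9, 1997.
\bibitem{Sch} R.~Scharlau. Paare alternierender Formen. \emph{Math. Z.} 147, 1976.
\bibitem{Wilson} J.~B. Wilson. The threshold for subgroup profiles to agree is
logarithmic. \emph{Theory Comput.} 15, 2019.
\bibitem{ZWZ} W.~Zhang, Z.~Wang and J.~Zhuang. On applications of polynomial-time
group isomorphism algorithm. arXiv:2611.18084.
\end{thebibliography}

\end{document}
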